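\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint,times,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Dt}{\overline{\partial}_t}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}

\title{H\"older regularization for a transport equation with nonlocal drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Silvestre and Vicol conjectured that the C\'ordoba--C\'ordoba--Fontelos equation
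\[
\partial_t\theta+u\,\partial_x\theta=0,\qquad u=H\theta,
\]
regularizes bounded data in a H\"older space. We prove that there is a universal $\alpha>0$ such that every smooth solution obeys
\[
[\theta(t)]_{C^\alpha}\le 8\,\|\theta_0\|_{L^\infty}^{1-\alpha}\,t^{-\alpha}.
\]
No symmetry, sign or monotonicity is assumed. Thus the first singularity is never a jump or a needle. Reversing time, we find that every nonconstant smooth solution blows up. Our exponent is much smaller than the conjectured value $1/2$, which recent numerical work suggests is too large.
\end{abstract}
\maketitle

\section{Introduction}

The equation
\begin{equation}\label{CCF}
\partial_t\theta+u\,\partial_x\theta=0,\qquad
u=H\theta=\frac1\pi\, p.v.\!\int_\R\frac{\theta(y)}{y-x}\dd y,
\end{equation}
is a one-dimensional model of the surface quasi-geostrophic and Birkhoff--Rott equations. C\'ordoba, C\'ordoba and Fontelos \cite{CCF05,CCF06} showed that its solutions can form singularities in finite time. This paper asks how bad these singularities can be. The maximum principle allows a jump. It also allows a \emph{needle}, that is, a bump which shrinks to a point without losing height.

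We first recall what is known. Other blowup proofs were given in \cite{CC10,Kis,SV}, and the equation with dissipation was studied in \cite{Dong,Kis,LR}. Silvestre and Vicol \cite[Conjecture 7.1]{SV} proposed that \eqref{CCF} regularizes like a Hamilton--Jacobi equation, so that the $L^\infty$ norm of the datum controls the $C^{1/2}$ norm at positive times. They proved a stationary version for even monotone functions. Hoang and Radosz \cite{HR} studied the alternative between cusps and needles in a simplified model, for which Li and Zhang \cite{LZ} recently excluded needles. For \eqref{CCF} itself, H\"older bounds are available for special solutions. Self-similar solutions were constructed in \cite{HQWW}, and, as reported in \cite{LZ}, Castro, Enciso and Fern\'andez showed that the solution with datum $(1+x^2)^{-1}$ stays bounded in $C^{2/5}$ until it blows up. The unstable profiles computed in \cite{EF,Wang} have H\"older exponents close to $0.38$ and $0.32$, so the exponent $1/2$ is not expected for general data.

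Our main result is that the regularization does take place, for all data.

\begin{theorem}\label{thm:main}
There is a universal $\alpha>0$ such that every smooth solution of \eqref{CCF} on $[0,T]$ satisfies
\[
[\theta(t)]_{C^\alpha}\le 8\,\|\theta_0\|_{L^\infty}^{1-\alpha}\max(t,T-t)^{-\alpha},\qquad 0\le t\le T.
\]
\end{theorem}

Smooth solutions are defined in Section~\ref{sec:prelim}. They may be decaying, periodic, or have different limits at $\pm\infty$. The following consequences are immediate.

\begin{corollary}\label{cor:main}
A smooth solution stays bounded in $C^\alpha$ up to its blowup time, so it forms neither jumps nor needles. If $\theta_0$ is not constant, the lifespan is at most $\big(8\|\theta_0\|_{L^\infty}^{1-\alpha}/[\theta_0]_{C^\alpha}\big)^{1/\alpha}$.
\end{corollary}

The second statement covers strictly monotone data, which the blowup proofs quoted above do not reach.

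The estimate is false for weak solutions. The shrinking semicircle $c(1-x^2/t^2)_+^{1/2}$, $t<0$, forms a needle \cite{CC09,SV}. A proof must therefore tell a smooth solution apart from the steady edge $x_+^{1/2}$, no matter how small the scale at which the edge is rounded. The main ideas are the following.
\begin{enumerate}
\item At a global minimum $x$, the quantity $\int(\theta(x+z)-\theta(x))|z|^{-1}\dd z$ strictly decreases along the flow of a smooth solution, although $x_+^{1/2}$ is steady. This is the borderline case of the weighted inequalities of \cite{CCF06}. We need such an inequality at approximate minima. There the edge faces a slightly tilted plateau, which produces a small error at each of arbitrarily many scales.
\item The plateau is transported almost passively. In Section~\ref{sec:passive} we build a corrector whose decay pays for the errors that are quadratic in its fluctuations. The linear errors are removed exactly by a normal form, in the spirit of \cite{Shatah}.
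\item Small steep fronts on the plateau are not passive. We control them with the inequality that is being proved, applied at their feet. The functional of Section~\ref{sec:functional} is therefore recursive, and its dissipation is proved by induction in Section~\ref{sec:dissipation}.
\item In Section~\ref{sec:holder} a first contact argument, as in \cite{KNV}, gives a weak Harnack inequality near approximate minima. Time reversal gives one near approximate maxima, and the two together imply the theorem. Compare \cite{CS} for Hamilton--Jacobi equations.
\end{enumerate}
We do not obtain the optimal exponent, and we do not treat the viscous approximations considered in \cite{SV}. See Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Solutions and scaling}
A \emph{smooth solution} on $[0,T]$ is a function $\theta\in C^2([0,T]\times\R)$, bounded together with its first and second derivatives, such that $\theta_t+u\theta_x=0$ for a continuous $u$ with $u_x=-\Lambda\theta$. Here $\Lambda=(-\partial_x^2)^{1/2}$, so $u$ equals $H\theta$ up to a function of time. If $\theta$ is a solution, then so are $ab^{-1}\theta(at,bx)+c$ for $a,b>0$, the reflection $\theta(t,-x)$, and the time reversal $-\theta(T-t,x)$.

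\subsection{Logarithmic variables}
Fix a base point $x$ moving with the flow. Put $f(z)=\theta(x+z)-\theta(x)$ and $v(z)=u(x+z)-u(x)$. With $\sigma=e^s=|z|^{1/2}$ let
\[
g^\pm=f(\pm\sigma^2),\qquad a^\pm=g^\pm/\sigma,\qquad U^\pm=\pm v(\pm\sigma^2)/(2\sigma),
\]
regarded as functions of either $\sigma$ or $s$. Superscripts denote the two sides, and subscripts denote positive and negative parts. We write $|g|=|g^+|+|g^-|$, and similarly $|a|$ and $g_-$. A change of variables in \eqref{CCF} gives
\begin{equation}\label{logeq}
\partial_tg^\pm=-U^\pm g^\pm_\sigma=-U^\pm(a^\pm+a^\pm_s),\qquad 2U^\pm=\cK a^\mp+\cH a^\pm,
\end{equation}
where
\[
\cK a(s)=\frac1\pi\int\frac{a(\tilde s)\dd\tilde s}{\cosh(\tilde s-s)},\qquad
\cH a(s)=\frac1\pi\,p.v.\!\int\frac{a(\tilde s)\dd\tilde s}{\sinh(\tilde s-s)}.
\]
If $a$ is affine in $s$, then $\cK a=a$ and $\cH a=\frac\pi2a_s$. In particular the cusps $g^+=A\sigma$, $g^-=B\sigma$ have $U^-=A/2$ and $U^+=B/2$, and they keep their shape.

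\subsection{Elementary inequalities}

\begin{lemma}\label{lem:cover}
Let $\beta$ be a finite measure and $\tau>0$. Let $R\ge0$ be bounded and measurable on a set $E$, with $\beta([z-CR(z),z+CR(z)])\ge\tau R(z)^2$ for $z\in E$. Then $\int_ER\lesssim\|\beta\|/\tau$.
\end{lemma}
\begin{proof}
Vitali's lemma selects disjoint intervals $I_j$ of this form, with parameters $R_j$, such that every $z$ with $R(z)>0$ lies in some $5I_j$ with $R(z)\le2R_j$. Thus $\int_ER\lesssim\sum R_j^2\le\|\beta\|/\tau$.
\end{proof}

\begin{lemma}\label{lem:circle}
On a circle $\mathbb T$ write $\|\zeta\|^2=\int\zeta\Lambda\zeta$. With constants independent of the length of $\mathbb T$:
\begin{enumerate}
\item[(a)] if $\zeta=\zeta_1+\zeta_2$ is $\rho$-Lipschitz, then $\|\zeta\|^2\lesssim\|\zeta_1\|^2+\rho\|\zeta_2\|_{L^1}$;
\item[(b)] $|\int U\zeta'\Lambda\zeta|\lesssim\|\Lambda\zeta\|_{L^\infty}\|\zeta\|\,\|U\|$.
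\end{enumerate}
\end{lemma}
\begin{proof}
(a) For a standard mollifier $\phi_\tau$, Plancherel's theorem gives $\|\zeta\|^2\approx\int_0^{|\mathbb T|/2}\!\int|\phi_\tau'*\zeta|^2\dd\sigma\dd\tau$. Also $|\phi'_\tau*\zeta|\le|\phi'_\tau*\zeta_1|+\min(\rho,|\phi'_\tau*\zeta_2|)$. By Lemma~\ref{lem:cover}, the set of $(\sigma,\tau)$ where $|\phi'_\tau*\zeta_2|>k$ has area $\lesssim\|\zeta_2\|_{L^1}/k$. Integrate this against $2k\dd k$ on $(0,\rho)$.

(b) Let $\Phi$ be the holomorphic extension of $-\Lambda\zeta+i\zeta'$, and let $y$ be the distance to the boundary. Since $\operatorname{Re}\Phi$ is bounded, $y|\Phi'|\lesssim\|\Lambda\zeta\|_{L^\infty}$. Now $2\zeta'\Lambda\zeta=-\operatorname{Im}\Phi^2$, and
$\|\Phi^2\|^2_{\dot H^{-1/2}}\approx\iint y^2|\Phi\Phi'|^2\lesssim\|\Lambda\zeta\|_{L^\infty}^2\|\zeta\|^2$.
\end{proof}

\section{Control of a passive scalar via a corrector}\label{sec:passive}

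For a function $G(\sigma)$ put $G_r(\sigma)=e^{-r}G(e^r\sigma)$. Fix a smooth probability density $p$ which is positive exactly on $(1,2)$, and let $\mathsf P$ be the projection onto affine functions in $L^2(p\dd\sigma)$. Let $\beta(r)$ be the slope of $\mathsf PG_r$, and set
\[
\tilde G_r=G_r-\mathsf PG_r,\qquad\xi(r)=\|\tilde G_r\|_{H^{1/2}(e^{-2w},e^{2w})}.
\]
The absolute constant $w$ is fixed by the next proposition.

\begin{proposition}\label{prop:Q}
There are $w\ge10$ and a functional $\cQ(G,\rho)\ge0$, defined for $\rho>0$ and bounded $G$ on $I=(e^{-w/2},e^{w/2})$, with the following properties.
\begin{enumerate}
\item[(a)] $\cQ$ is convex in $G$ and is unchanged when a constant is added to $G$. For $|G|\lesssim\rho$ it is $O(\rho^2)$, and it is $O(\rho)$-Lipschitz in $\rho$ and in $G\in L^1(I)$.
\item[(b)] Suppose that, for $r$ in an interval, $G$ is $2\rho(r)$-Lipschitz on $|s-r|\le6w$. Then $\cQ(G_r,\rho)=c_1\beta^2+O(\rho\xi)$ and $\partial_\rho\cQ=O(\xi)$. Moreover there is a subgradient $\cQ'$ such that, for any constant $\bar U>0$ and any $\tilde U$,
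\[
-\int\cQ'\,(\bar U+\tilde U)\,\partial_\sigma G_r\le\bar U(\partial_r\Pi-\xi^2)+\beta^2\!\int k_0\tilde U+C\rho\,\xi\,\|\tilde U\|_{H^{1/2}(I)}.
\]
Here $c_1$ and $k_0\in C_c^\infty(I)$ are fixed, and $\Pi(r)=O(\rho^2)$ depends only on $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take a positive combination of a fine part $\cQ_1$ and a coarse part $\cQ_0$. Everything except the displayed inequality will be clear from their formulas. We call $\partial_rO(\rho^2)$ a \emph{flux}. A function of size $O(\rho^2)$ differs from its bounded translates in $r$ by a flux.

\emph{The fine part.} Let $\chi\in C_c^\infty(I)$ and $\zeta=\chi\tilde G_r$, viewed on a circle containing $I$. Choose $\rho_1=C_\chi\rho$ so that $\zeta$ is $\rho_1$-Lipschitz in case (b). Define
\[
\cQ_1=\min_{\zeta=\zeta_1+\zeta_2}\Big(\tfrac12\|\zeta_1\|^2+\rho_1\|\zeta_2\|_{L^1}\Big).
\]
For a minimizer, $\Lambda\zeta_1\in\rho_1\operatorname{sign}\zeta_2$ is a subgradient with respect to $\zeta$, and $\|\zeta_1\|\le\|\zeta\|$. Lemma~\ref{lem:circle}(a) gives $\cQ_1\ge c_2\|\zeta\|^2$, with $c_2$ independent of $\chi$ and $w$. We have
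\begin{equation}\label{chain}
\zeta'\Lambda\zeta_1=\zeta_1'\Lambda\zeta_1+\rho_1|\zeta_2|'.
\end{equation}
The quantity to estimate is $-\int\Lambda\zeta_1\,\chi\,(1-\mathsf P)\big[(\bar U+\tilde U)(\beta+\tilde G_r')\big]$.

Write $\chi\tilde G_r'=\zeta'-\chi'\tilde G_r$. All terms containing $\tilde U$ are $O(\rho\xi\|\tilde U\|_{H^{1/2}})$. For $\int\tilde U\zeta'\Lambda\zeta_1$ this follows from \eqref{chain} and Lemma~\ref{lem:circle}(b), and for the others from the Cauchy--Schwarz inequality. By \eqref{chain}, $\int\zeta'\Lambda\zeta_1=0$. Hence, with $\chi_1=\chi'+\chi$, the coefficient of $\bar U$ is
\begin{equation}\label{fine}
\int\Lambda\zeta_1\,\big(-\zeta+\chi_1\tilde G_r+\chi\mathsf P\tilde G_r'\big)\le-c_2\|\chi\tilde G_r\|^2+\tfrac12\|\chi_1\tilde G_r\|^2+C\xi\|\tilde G_r\|_{L^2}.
\end{equation}

Let $E(s)=\sigma^{-1}\int_0^{\sigma/2}|G(\sigma+\tau)-2G(\sigma)+G(\sigma-\tau)|^2\tau^{-2}\dd\tau=O(\rho^2)$. Up to $O(\xi\|\tilde G_r\|_{L^2})$, the quantity $\|\chi\tilde G_r\|^2$ is an absolute multiple of $\int\chi(e^{s-r})^2e^{2(s-r)}E(s)\dd s$. This equals $E(r)\int\chi^2\sigma\dd\sigma$ plus a flux. The same holds for $\chi_1$. Take $\chi=e^{-\sigma}\chi_0$, where the cutoff $\chi_0$ equals $1$ on $[1,2]$ and varies very slowly in $\log\sigma$. Then $\int\chi_1^2\sigma\le\int(\chi_0')^2\sigma$ is as small as we wish. This fixes $\chi$ and $w$, and bounds \eqref{fine} by $-cE(r)+C\xi\|\tilde G_r\|_{L^2}$ plus a flux.

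\emph{The coarse part.} For a small $\tau$ let $e_\tau(\sigma)=\tau^{-2}(G_r(\sigma+\tau)-G_r(\sigma))^2$. Then
\[
e_{2\tau}(\sigma)=\tfrac12\big(e_\tau(\sigma)+e_\tau(\sigma+\tau)\big)-d_\tau(\sigma)^2,\qquad d_\tau(\sigma)=\frac{G_r(\sigma+2\tau)-2G_r(\sigma+\tau)+G_r(\sigma)}{2\tau}.
\]
Put $p_2(\sigma)=p(\sigma/2)/2$ and $\bar p(\sigma)=\frac12(p_2(\sigma)+p_2(\sigma-\tau))$. The weight $\varpi=\int_0^\sigma(p-\bar p)$ is nonnegative and compactly supported. Define $\cQ_0=\int\varpi e_\tau$. The terms containing $\tilde U$ have the stated form, by inserting $G_r=\mathsf PG_r+\tilde G_r$. With $\Pi_0(r)=\int pe_\tau$ and $E_0(r)=\int p_2d_\tau^2$, the coefficient of $\bar U$ is
\[
\int\varpi'e_\tau=\Pi_0(r)-\Pi_0(r+\log2)-E_0(r).
\]

\emph{Conclusion.} The convolution of $G_r$ with the tent kernel of width $\tau$ has second derivative $2d_\tau(\cdot-\tau)/\tau$. Locally, its squared $L^2$ distance to $G_r$ is $O(\tau\int E)$. Chaining overlapping intervals, we get
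\[
\|\tilde G_r\|^2_{L^2(e^{-3w},e^{3w})}\lesssim\int_{r-4w}^{r+4w}(\tau E+\tau^{-2}E_0),\qquad
\xi^2\lesssim\int_{r-4w}^{r+4w}(E+\tau^{-2}E_0).
\]
It remains to take $\tau$ small, then $C'$ large, then $C''$ large, and $\cQ=C''(\cQ_1+C'\cQ_0)$.
\end{proof}

\section{A recursive functional}\label{sec:functional}

Two absolute constants, a small $\eps$ and a large $C_0$, are fixed in Section~\ref{sec:dissipation}. After them we choose a small $\kappa$, and put
\[
\delta=\kappa^{1/10},\qquad\nu=\kappa^{10},\qquad K=\kappa^{-100}.
\]
Until Section~\ref{sec:holder}, implicit constants depend neither on $\kappa$ nor on $\theta$, and $o(1)$ refers to $\kappa\to0$.

\subsection{Definition}
Let $\phi=c\exp(-1/(w^2-s^2))\mathbf 1_{|s|<w}$ have integral one. Let $\psi\in C_c^\infty(-w,w)$ satisfy $\int\psi=1$ and $\int\psi e^s=0$. With $c_\phi=1/\int\phi e^s$, define
\begin{gather*}
h(r)=\int\phi(s-r)(g^++g^-)\dd s,\qquad q(r)=e^{-r}\int\psi(s-r)(g^+-g^-)\dd s,\\
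A^\pm(r)=c_\phi e^{-r}\partial_r\!\int\phi(s-r)g^\pm\dd s,\qquad A=\max(A^+,A^-,0),\qquad\underline A(r)=\min_{|s-r|\le2w}A(s).
\end{gather*}
On a cusp, $A^\pm$ are the two coefficients and $q=0$. Adding a constant to $f$ changes neither $A^\pm$ nor $q$.

Given $m\in\R$ and $\mu>0$, write $\ell=e^{2m}$. The functional is
\[
Z_m^\mu(t,x)=Y(m)+(1-\eps)\int_m^{m+10w}h\dd r,\qquad Y'=h+\eta N\ \text{ on }(-\infty,m],\quad Y(-\infty)=0.
\]
The switch $\eta$ turns the correction $N$ off when the scale $r$ is dominated by other scales:
\begin{gather*}
\eta(r)=\eta_0\Big(\frac{Y(r)}{C_0e^r\underline A(r)}\Big)\,\eta_0\Big(\frac{V(r)}{C_0e^r\underline A(r)}\Big),\\
V(r)=\mu\ell e^{3(r-m)/2}+\sup_{r-6w\le s\le m+3w}e^{3(r-s)/2}e^s\big(|A^+(s)|+|A^-(s)|\big).
\end{gather*}
Here $\eta_0$ is smooth and nonincreasing, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. We set $\eta=0$ if $\underline A=0$.

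The correction is built from a lower envelope $G$ of $f$. For $\sigma=e^s$ let $\rho=\kappa A(s)$, $d=\kappa^2A(s)\sigma$ and $\mu'=A(s)/(\nu\sigma)$, and put
\begin{gather}
W(y)=\sup_{m'\le s-30w}\big(Z_{m'}^{\mu'}(t,x+y)-\mu'e^{2m'}\big)\ge0,\qquad\Psi(y)=\frac{d\,W(y)}{W(y)+Kd},\notag\\
G(\sigma)=\min\Big\{0,\ \min_{|\sqrt{|y|}-\sigma|\le\sigma/2}\Big[\max\Big(f(y)-\Psi(y),-\frac{\rho\sigma}{10}\Big)+\rho\big|\sigma-\sqrt{|y|}\big|\Big]\Big\}.\label{defG}
\end{gather}
Note that $0\le\partial_W\Psi\le1/K$ and $0\le d\,\partial_d\Psi\le\Psi\le\min(d,W/K)$. If $G(\sigma)<0$, every minimizer has $|\sqrt{|y|}-\sigma|\le\sigma/10$. Finally, with all coefficients evaluated at $r$,
\[
N(r)=-2\int\phi(s-r)G\dd s+e^r\Big(\frac{\cQ(G_r,\kappa A)}{\kappa^{1/2}A}+\sum_\pm\cR\big(\vartheta(A^\mp/A)\big)[\pm q]+\kappa A\Big).
\]
Here $[q]$ is $q$ truncated to $[-\delta^{1/4}A,\delta^{1/4}A]$. The function $\vartheta$ is $1$-Lipschitz, is the identity on $[-\kappa,\kappa]$, and vanishes outside $[-2\kappa,2\kappa]$. The function $\cR$ is given by \eqref{defR} below. It does not depend on $\theta$, and it satisfies $\cR(0)=0$ and $|\cR'|\lesssim1$ on $[-\kappa,\kappa]$.

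The recursion terminates. Indeed, $N(r)$ is needed only where $V\le2C_0e^r\underline A$. There
\begin{equation}\label{recursion}
\mu e^{(m-r)/2}\lesssim e^{-r}\underline A(r)\lesssim\|\theta_x\|_{L^\infty},
\end{equation}
so $\mu'\ge2\mu$. Also $\eta\equiv0$ once $\mu\ge\mu_*:=C\|\theta_x\|_{L^\infty([0,T]\times\R)}$. Thus $Z_m^\mu$ is defined for $\mu\ge2^{-n}\mu_*$ by induction on $n$. The same induction shows that it is locally Lipschitz in $(t,x,m,\mu)$, uniformly as $m\to-\infty$.

\subsection{First properties}
Where $N$ is needed, $A(s)\approx A(r)$ for $|s-r|\le2w$, and
\begin{equation}\label{Nbound}
0\le N\lesssim\kappa e^rA.
\end{equation}
The $\cQ$ term is $O(\kappa^{1/2})$-Lipschitz in $G\in L^1(\mathrm ds)$, and it only involves a set where $\phi\gtrsim1$. Hence, for $|G|\lesssim\kappa e^rA$,
\begin{equation}\label{Nmono}
N\text{ is convex and nonincreasing in }G,\qquad N(G+c)=N(G)-2c.
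\end{equation}
By \eqref{Nbound}, $\eta N$ is nonincreasing and $O(\kappa)$-Lipschitz in $Y$ and in $V$.

\begin{lemma}\label{lem:param}
Let $\ell_*=e^{40w}\ell$.
\begin{enumerate}
\item[(a)] $|\partial_\mu Z_m^\mu|\lesssim\kappa\ell$ and $|Z_m^\mu|\lesssim\int_{|z|\le\ell_*}|f|\,|z|^{-1}\dd z$.
\item[(b)] If $f\ge f_*$ on $[-\ell_*,\ell_*]$ for a constant $f_*$, then $Z_m^\mu-Z_{m-1}^\mu\lesssim\fint_{|z|\le\ell_*}(f-f_*)$.
\item[(c)] If $m_2\ge m+10w$ and $\mu_2>0$, then
\[
\int_m^{m_2+10w}|g|\dd s\lesssim(Z_{m_2}^{\mu_2}-Z_m^\mu)_++\mu\ell+\mu_2e^{2m_2}+\int_{m-w}^{m_2+11w}g_-\dd s.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The parameters enter the equation for $Y$ only through $V$. By comparison, increasing $V$ decreases $Y$, and a change of $V$ changes $Y(m)$ by at most $C\kappa\int_{-\infty}^m|\Delta V|$. With \eqref{Nbound} this gives (a).

For (b), $V$ increases with $m$, so only the scales $r\in[m-1,m+10w]$ can contribute positively. There $h$ and $e^rA$ are bounded above by a multiple of the mean of $f-f_*$.

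For (c), $h$ has weight at least $\eps$ in $Z_{m_2}^{\mu_2}-Z_m^\mu$ on all of $[m,m_2+10w]$, and the new terms $\eta N$ are nonnegative. The change in $Y(m)$ is at most $C\kappa(\mu\ell+\mu_2e^{2m_2}+\int_m^{m_2+4w}|g|)$, and the last term is absorbed.
\end{proof}

By (a), $\eta N$ is $O(1)$-Lipschitz in the quantities $e^sA^\pm(s)$ and $e^rq$, including their appearance in $\rho$, $d$ and $\mu'$.

\section{Dissipation at approximate minima}\label{sec:dissipation}

We measure the size of $f$ and the strain created by the far field by
\[
X=\sup_{\varrho\le\ell_*}\Big(\frac\ell\varrho\Big)^{1/3}\fint_{|z|\le\varrho}|f|,\qquad
\Theta=\sup_{\zeta\in\mathbb C,\ |\zeta|\le\ell_*/2}\Big|\int_{|z|>\ell_*}\frac{f(z)\dd z}{(z-\zeta)^2}\Big|.
\]
By Lemma~\ref{lem:param}(a), $|Z|\lesssim X$. We write $\Dt Z=\limsup_{\tau\downarrow0}(Z(t)-Z(t-\tau))/\tau$, where the base point follows the flow and $m,\mu$ are fixed.

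\begin{proposition}\label{prop:key}
Let $t>0$ and $Z=Z_m^\mu(t,\cdot)$. Suppose that $Z(x)\ge0$, and that
\begin{align}
f(z)&\ge-K^{-1}(Z(x)-Z(x+z))_+-\nu\mu|z|&&\text{for }|z|\le e^{2w}\ell_*,\tag{H1}\\
f(z)&\ge-K^{-1}Z(x)-\nu\mu|z|&&\text{for }|z|\le e^{2w}\ell_*,\tag{H2}\\
Z^{\mu_2}_{m+10w}(x)&\le Z(x)+e^{20w}\mu\ell&&\text{for some }\mu_2\le\mu.\tag{H3}
\end{align}
If $\kappa$ is a sufficiently small absolute constant, then
\[
\Dt Z(x)\le-cX^2/\ell+C(\mu^2+\Theta^2)\ell,
\]
with absolute constants $c,C>0$ independent of $\kappa$.
\end{proposition}

The proof occupies this section. By the induction following \eqref{recursion}, we may assume the proposition for the parameters $\mu'$ that occur in $G$. The constants $c,C$ come from the linear estimate, Lemma~\ref{lem:linear}. The inductive hypothesis enters only through terms with an $o(1)$ factor, so the constants do not deteriorate.

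Note that (H2), (H3) and Lemma~\ref{lem:param}(c) give
\begin{equation}\label{top}
\int_m^{m+20w}|g|\dd s\lesssim\mu\ell+Z/K.
\end{equation}

\subsection{The negative part is small at every scale}
Let $n(s)=\sup_{|z|\le e^{2s}}f_-$.

\begin{lemma}\label{lem:touch}
For $r\le m$ we have $\nu^{-1}n(r+12w)+\int_{r-5w}^{r+12w}|g|\dd s\lesssim Y_+(r)+V(r)$.
\end{lemma}
\begin{proof}
Put
\[
\cM(r)=\mu\ell e^{3(r-m)/2}+\sup_{r-5w\le s\le m+19w}e^{3(r-s)/2}\Big(n(s)+\int_s^{s+1}|g|\Big).
\]
Since $|Y'|\lesssim\cM$, we have
\begin{equation}\label{Mgrow}
(Y_++\cM)(s)\lesssim e^{3(s-r)/2}(Y_++\cM)(r),\qquad r\le s\le m.
\end{equation}

\emph{Step 1. We show that $n(r)\lesssim\nu(Y_++\cM)(r)$.} Since $Z\lesssim(Y_++\cM)(m)$, (H2) gives this bound for $r\ge m-10w$, and even with $n(m+20w)$ on the left.

Let $r<m-10w$, and let $f(z_0)=-n(r)<0$ with $|z_0|\le e^{2r}$. Choose $z$ minimizing $f(z)+n(r+12w)e^{-2r}|z-z_0|$ on $|z|\le e^{2(r+12w)}$. Then $|z|\le2e^{2r}$ and $f(z)\le-n(r)$. Moreover $f$ is touched from below at $z$ by a cone of slope $O(e^{-2r}\cM(r))$. Denote by $Y^z$ the function $Y$ for the base point $x+z$. Since $N\ge0$, the cone gives $Y^z(r+10w)\ge-C\cM(r)$.

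We now compare the equations for $Y^z$ and $Y$ at a scale $s\ge r+10w$. The new increment is $f(z+\cdot)+|f(z)|$. The translation changes $h$, $e^sA^\pm$, $e^sq$ and $V$ by $O(\iota)$, where $\iota=e^{(r-s)/2}\cM(r)$. The added constant raises $h$ by exactly $2|f(z)|$. Using the same physical point $x+y$ as a competitor in \eqref{defG}, we see that $G$ rises by at most $|f(z)|+O(\iota)$. By \eqref{Nmono}, $\eta N$ drops by at most $2|f(z)|+O(\iota)$ at equal values of $Y$. If $\iota$ or $|f(z)|$ is not small compared with $e^s\underline A$, this follows directly from \eqref{Nbound}.

Thus the right side of the equation drops by $O(\iota)$ at most. It is nonincreasing in $Y$, and $\int\iota\dd s\lesssim\cM(r)$. Hence $Z(x)-Z(x+z)\lesssim(Y_++\cM)(r)$, and (H1) proves the claim.

\emph{Step 2. We show that $\cM\lesssim Y_++V$.} Let
\[
\cM_0(r)=\mu\ell e^{3(r-m)/2}+\sup_{r-5w\le s\le m}e^{3(r-s)/2}\int_s^{s+1}h_+.
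\]
Step 1, \eqref{top} and \eqref{Mgrow} give $\cM\lesssim\cM_0+\nu(Y_++\cM)$, and so $\cM\lesssim\cM_0+\nu Y_+$. Therefore
\[
Y'\ge h\ge h_+-C\nu(Y_++\cM_0).
\]
We integrate with the factor $\varpi(s)=\exp(-C\nu\int_s^r\mathbf 1_{Y>0})$. It varies slowly, so $\int_{-\infty}^r\varpi\cM_0\lesssim\int_{-\infty}^r\varpi h_++\cM_0(r)$. We obtain $\int_{r-1}^rh_+\lesssim Y_+(r)+\nu\cM_0(r)$. On the other hand $c_\phi h'=e^s(A^++A^-)$, so $\cM_0(r)\lesssim\int_{r-1}^rh_++V(r)$. Hence $\cM\lesssim Y_++V$. With Step 1 and \eqref{Mgrow}, this proves the lemma.
\end{proof}

\subsection{Size and deviation}
Let $\lambda(r)=\exp\int_r^m\partial_Y(\eta N)$ for $r\le m$. Set $\lambda=1-\eps$ on $(m,m+10w]$, and $\lambda=0$ afterwards. On $(-\infty,m)$ we have $\lambda\le1$ and $|\lambda'|\lesssim\kappa\lambda$. Linearizing the equation for $Y$ and using Fatou's lemma, we get
\begin{equation}\label{dZ}
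\Dt Z\le\int\lambda\,\partial_th\dd r+\int_{-\infty}^m\lambda\,\Dt(\eta N)\dd r,
\end{equation}
where $Y$ is held fixed in $\Dt(\eta N)$.

Write $I_s=(s-1,s+1)$, and define
\begin{gather*}
\mathfrak d(s)=\sum_\pm[a^\pm]^2_{H^{1/2}(I_s)}+\int_{I_s}a^+_+\int_{I_s}a^-_+,\quad
P=\int_{-\infty}^{m+7w}\!\lambda\mathfrak d,\quad\Omega=(\mu+\Theta)e^m+\int_m^{m+20w}\!|a|,\\
S(r)^2=\int_{-\infty}^{m+7w}e^{-|r-s|/2}\big(\mathfrak d(s)+\|a\|^2_{L^1(I_s)}\big)\dd s+e^{-|r-m|/2}\Omega^2,\\
D(r)^2=\int_{-\infty}^{m+7w}e^{-|r-s|/2}\mathfrak d(s)\dd s+e^{-|r-m|/2}S(m)^2.
\end{gather*}
Thus $S$ is the size of $a$ at scale $r$, and $D$ is its deviation from a one-sided cusp. Both change by at most a factor $e^{\tau/4}$ over a distance $\tau$. The means of $a^\pm$ on neighboring unit intervals differ by $O(\sqrt{\mathfrak d})$. Summing these differences, starting from $r$ or from $m$, gives
\begin{equation}\label{SD}
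D\lesssim S\lesssim|A^+|+|A^-|+D,\qquad X^2/\ell+S(m)^2+\int_{-\infty}^m\lambda D^2\lesssim P+\Omega^2.
\end{equation}

Except in the proof of Lemma~\ref{lem:linear}, we cut $a^\pm$ off at $s=m+6w$ inside $\cK$ and $\cH$. For $r\le m+3w$, the omitted part of $U^\pm$ is smooth near scale $r$ and has size $O(\Omega e^{r-m})=O(D^2/S)$. The kernels decay like $e^{-|s|}$. So on the window $|s-r|\le2w$,
\begin{equation}\label{local}
\|a^\pm-A^\pm(r)\|_{H^{1/2}}+\|U^\pm-A^\mp(r)/2\|_{H^{1/2}}\lesssim D(r).
\end{equation}
Since cusps keep their shape, it follows that
\begin{equation}\label{rates}
|\partial_rA^\pm|+|q|\lesssim D,\qquad e^r\big(|\partial_tA^\pm|+|\partial_tq|\big)\lesssim SD.
\end{equation}

We also have $Y_++V\lesssim e^rS$, with a constant independent of $C_0$ once $\kappa$ is small. Hence Lemma~\ref{lem:touch} gives $a^\pm\ge-C\nu S$ on the window. Suppose that $D\le cS$ for a small absolute $c$. By \eqref{SD} and the product term in $\mathfrak d$, exactly one of $A^\pm$ is then comparable to $S$. After a reflection,
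\begin{equation}\label{onesided}
A=A^+\approx S,\qquad\|a^-_+\|_{L^1}\lesssim D^2/A,\qquad\|a^-\|_{L^1}\lesssim\nu A+D^2/A.
\end{equation}

Call $r\le m$ \emph{flat} if $D\le\delta^{1/2}S$, and \emph{active} if $\eta(r)>0$. We fix $C_0$ so large that $\eta=1$ and $\lambda'=0$ within distance $10w$ of every flat scale. The flat scales form a compact subset of $(-\infty,m-10w)$. Indeed $D\gtrsim e^{(r-m)/2}S$, and as $r\to-\infty$ we have $A^\pm=O(e^r)\ll S$. This last fact is what fails for the semicircle.

\subsection{The linear term}
Put $J(r)=\sum_\pm\int\phi(s-r)\,a^\mp_-\,\cK a^\pm_+\dd s$.

\begin{lemma}\label{lem:linear}
If $\eps$ is small, then $\int\lambda\,\partial_th\le-cP+C\Omega^2+\int_{-\infty}^m\lambda J$.
\end{lemma}
\begin{proof}
Let $\omega=\lambda*\phi$ and $\chi=\sqrt\omega$. By \eqref{logeq}, the left side is $-\sum_\pm\int\omega U^\pm(a^\pm+a^\pm_s)$. The part of $f$ outside $[-\ell_*,\ell_*]$ contributes $O(\Theta e^s)$ to $U^\pm$ and $U^\pm_s$, and hence $O(\Omega S(m))$ in total. So we may cut $a$ off at $m+20w$.

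Let a tilde denote evaluation at $\tilde s$, and put $k=\cosh(s-\tilde s)/\sinh^2(s-\tilde s)$. Integration by parts and symmetrization turn the left side into
\begin{equation}\label{linid}
-\frac1{4\pi}\sum_\pm\iint(\chi a^\pm-\tilde\chi\tilde a^\pm)^2k-\frac1{2\pi}\iint\frac{(\omega+\tilde\omega)\,a^+\tilde a^-}{\cosh(s-\tilde s)}+\mathrm{Rem}.
\end{equation}
The remainder is a combination of $\int\omega_sa^\pm\cH a^\pm$, of $\int\omega_sa^\pm\cK a^\mp$, and of double integrals of products $a\tilde a$ against kernels bounded by $(\chi-\tilde\chi)^2k+|\omega-\tilde\omega|/|\sinh(s-\tilde s)|$.

The weight varies for three reasons.
\begin{itemize}
\item The variation of $\lambda$ on $(-\infty,m)$ contributes $O(\int|\lambda'|S^2)$ to the remainder. This is $O(\kappa\delta^{-1}\int\lambda D^2)$, because $\lambda'=0$ at flat scales.
\item The jump at $m$ contributes $O(\eps S(m)^2)$.
\item The jump at $m+10w$ occurs where $\|a\|_{L^1}\le\Omega$. It contributes $O(\Omega S(m))$, apart from the term with $\cH$. For that term we use $|\omega_s|\lesssim\chi^{3/2}$ to get the bound
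\[
\|a\|_{L^1}^{1/2}\|\chi a\|_{L^2}^{1/2}\|\chi\cH a\|_{L^4}\lesssim\Omega^{1/2}(E+S(m)^2)^{3/4}.
\]
Here the norms are local, and $-E$ is the first term in \eqref{linid}.
\end{itemize}

In the second term of \eqref{linid} use $-a^+\tilde a^-\le-a^+_+\tilde a^-_++a^+_+\tilde a^-_-+a^+_-\tilde a^-_+$. Up to errors of the three kinds above, the first product together with $-E$ is at most $-c(P+E)$, and the other two products give $\int_{-\infty}^m\lambda J+O(\nu S(m)^2)$. We conclude by \eqref{SD} and Young's inequality. This fixes $\eps$.
\end{proof}

\subsection{The motion of the envelope}
Let $-\sigma_\tau^2$ be the relative position at time $t-\tau$ of the particle which is at $-\sigma^2$ at time $t$. Put
\[
\dot G(\sigma)=\liminf_{\tau\downarrow0}\frac{G(t,\sigma)-G(t-\tau,\sigma_\tau)}\tau,\qquad b(r)=e^{-r}\int_{r-2w}^{r+2w}(g^--G)\dd s.
\]
At flat scales we always use the orientation \eqref{onesided}. The next lemma says that $G$ is almost a supersolution of the transport equation. It is the only place where the inductive hypothesis is used.

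\begin{lemma}\label{lem:contact}
If $r$ is active, then on $|s-r|\le w$ the function $G$ is $O(\kappa A)$-Lipschitz in $\sigma$, and $-C\kappa^2A\sigma\le G\le\min(g^+,g^-,0)$. Moreover
\[
\int_{r-w}^{r+w}(\dot G)_-\dd s\lesssim\kappa^{1/2}S^2.
\]
If $r$ is flat, then $G$ is $2\kappa A$-Lipschitz on $|s-r|\le6w$, and
\[
\int_{r-w}^{r+w}(\dot G)_-\dd s\le o(1)\big(D^2+\kappa^{-1/2}\xi^2+Ab\big).
\]
\end{lemma}
\begin{proof}
Rescale so that $r=0$, leaving $a^\pm$ unchanged. By Lemma~\ref{lem:touch}, $f\ge-C\nu A$ and $\int|f|\lesssim A$ on $|s|\le5w$. Hence the maximum in \eqref{defG} equals $f-\Psi$, and the pointwise bounds on $G$ follow. Also $|A'|\lesssim A$ and $S\lesssim A+D$.

If $G(\sigma)=0$, then $\dot G(\sigma)\ge0$. Otherwise let $y$ be a minimizer in \eqref{defG}. Put $\sigma_y=\sqrt{|y|}$, $W=W(y)$ and $f^y=f(y+\cdot)-f(y)$.

\emph{Step 1. The point $x+y$ is again an approximate minimum.} By minimality,
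\begin{equation}\label{childtouch}
f^y(z)\ge-K^{-1}(W-W(y+z))_+-C\rho|z|,\qquad|z|\le\sigma^2/10.
\end{equation}
Suppose that $W>0$. Let the supremum defining $W$ be attained at $m_1$, and put $\ell_1=e^{2m_1}$. Within distance $e^{40w}\ell_1$ of $y$ we have $f\ge f_*:=f(y)-\Psi(y)-C\rho\ell_1$. Comparing $m_1$ with $m_1-1$ and using Lemma~\ref{lem:param}(b), we get
\begin{equation}\label{lower}
\mu'\ell_1^2\lesssim\int_{|z-y|\le e^{40w}\ell_1}(f-f_*)\lesssim A.
\end{equation}
Thus $\ell_1\lesssim\sqrt\nu$, and the constraint on $m_1$ is far from being attained. So $(y,m_1)$ remains a competitor for nearby $\sigma$. Differentiating its value in $\sigma$ gives the Lipschitz bounds on $G$.

Since $C\rho\le\nu\mu'$, \eqref{childtouch} and the maximality of $m_1$ give (H1)--(H3) for $Z_{m_1}^{\mu'}$ at $x+y$. Let $X_1,\Theta_1$ be the corresponding quantities, so that $W\lesssim X_1$. Comparing $m_1$ with larger values and using Lemma~\ref{lem:param}(c), we find
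\begin{equation}\label{upper}
\int_{\ell_1<|z|<\varrho}|f^y|\frac{\mathrm dz}{|z|}\lesssim\mu'\varrho+\frac{X_1}K\log\frac{e\varrho}{\ell_1},\qquad\ell_1\le\varrho\le c.
\end{equation}
If $W=0$, we set $\ell_1=0$ and omit all terms containing $X_1$ or $\Theta_1$. Then \eqref{upper} still holds, and $\Dt W\le0$ replaces the inductive hypothesis.

\emph{Step 2. The gain.} We call the case in which $r$ is flat and $y<0$ the \emph{main case}. Put $R=|\sigma-\sigma_y|+\ell_1/\kappa$ in the main case, and $R=1$ otherwise. If $R=0$, then $\dot G\ge0$, so assume $R>0$. Set
\[
\bar X=X_1(R/\ell_1)^{1/2}+(\mu'+S)R.
\]

Let $F$ be the holomorphic extension of $v+if$, and $\Xi(\zeta)=F(\zeta)-(A^-+iA^+)\sqrt\zeta$. As in \eqref{local}, $\|\Xi\|_{H^1(\mathcal A)}\lesssim D$ on the upper half annulus $\mathcal A=\{e^{-3w}\le|\zeta|\le e^{3w}\}$. Define
\[
\cE(\sigma)^2=\iint_{\mathcal A\cap\{|\zeta-y|\le2R\}}|\Xi'|^2,\qquad
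\mathfrak e(\sigma)=|\Xi(-\sigma^2)|+\sup_\zeta(\operatorname{Im}\zeta)^{1/2}|\Xi'(\zeta)|.
\]
The supremum is over a truncated cone of fixed large aperture with vertex $-\sigma^2$. The mean value inequality gives $\int\mathfrak e^2\lesssim D^2$, and $\varrho|\Xi'(y+i\varrho)|\lesssim\cE\lesssim D$ for $\varrho\le R$.

The part of $f$ outside $[-\ell_*,\ell_*]$ contributes $O(S)$ to $F'$ and to $\Theta_1$. For the remaining part, \eqref{upper} and the definitions of $X_1$ and $S$ give
\begin{equation}\label{means}
\fint_{|z|\le\varrho}|f^y|\lesssim\bar X\max\big((\varrho/R)^{1/3},\varrho/R\big).
\end{equation}
Now $F'(y+i\varrho)=\frac1\pi\int f^y(z)(z-i\varrho)^{-2}\dd z$ and $|F'(y+iR)|\lesssim S+\min(\cE/R,\mathfrak e/\sqrt R)$. We compare kernels with the one for $\varrho=R$. For $|z|\gg R$ their difference is $O(R|z|^{-3})$. So \eqref{upper} and \eqref{means} yield, for $\varrho\le R$,
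\[
\varrho|\Xi'(y+i\varrho)|\lesssim(\bar X+\cE)\Big(\frac\varrho R\Big)^{1/3},\qquad
\Theta_1\lesssim\frac{\mathfrak e}{\sqrt R}+(\mu'+S)\log\frac R{\ell_1}+\kappa^{1/2}\frac{X_1}{\ell_1}.
\]
Combining the first bound with $\varrho|\Xi'|\lesssim\cE$, as in \cite{BG}, we get
\begin{equation}\label{BG}
|\Xi(y)-\Xi(y+iR)|\lesssim\cE\log(2+\bar X/\cE).
\end{equation}
The second bound and the inductive hypothesis give
\[
\Dt Z_{m_1}^{\mu'}(x+y)\le-c\bar X^2/R+C\big((\mu'+S)^2R+\mathfrak e^2\big).
\]

At time $t-\tau$ we use the particle $y$ and the parameter $m_1$ as a competitor in \eqref{defG}. The value $f(y)$ is conserved. With $Q=\partial_W\Psi\,\bar X^2/R$, we obtain
\begin{equation}\label{Gdot}
\dot G\ge cQ-\rho\,|U^-(\sigma)-U^{\operatorname{sign}y}(\sigma_y)|-C\,\mathrm{Err},
\end{equation}
where
\[
\mathrm{Err}=\frac{(\mu'+S)^2R+\mathfrak e^2}K+\kappa|\dot A|R+\Big(\frac{|\dot A|}A+S+\mathfrak e\Big)\Big(\Psi+\frac{\mu'\ell_1}K\Big).
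\]
Here $|\dot A|\lesssim D(S+\mathfrak e)$ is the rate of change of $A(s)$ along the particle. The last two terms of $\mathrm{Err}$ come from the variation of $\rho$, $d$ and $\mu'$. In all cases $\mathrm{Err}\lesssim\kappa(S^2+\mathfrak e^2)$.

\emph{Step 3. The gain controls the logarithm.} With $L=\log(1/\kappa)$, we claim that
\begin{equation}\label{logbound}
\rho\,\cE\log(2+\bar X/\cE)\lesssim L\rho\,\cE+o(1)Q+\kappa D^2.
\end{equation}
If $W\le Kd$, then $Q\ge\bar X^2/(4KR)$. The claim follows from $\cE\log(2+\bar X/\cE)\lesssim L\cE+K^{-2}\bar X$ and $\rho R\le\bar X$.

Let $W>Kd$. By \eqref{local} and \eqref{means}, the mean oscillation of $f$ on $(y-\varrho,y+\varrho)$ is $\lesssim\min(S,\bar X(\varrho/R)^{1/3})\le(S\bar X)^{1/2}(\varrho/R)^{1/6}$ for $\varrho\lesssim\ell_1$. Summing over dyadic $\varrho$ and using Lemma~\ref{lem:param}(a), we get $W^2\lesssim S\bar X$. Also $W\lesssim\bar X$. Therefore $Q\gtrsim Kd^2(1+\bar X/S)$. The left side of \eqref{logbound} is $\lesssim\rho S(1+\bar X/S)^{1/2}\lesssim o(1)Q+\kappa S^2$. This suffices, because $S^2\lesssim A^2+D^2$ and $A^2\ll Kd^2$.

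\emph{Step 4. Outside the main case.} Now $R=1$. By \eqref{BG}, \eqref{Gdot} and \eqref{logbound},
\[
\dot G\ge cQ-C\kappa L(S^2+\mathfrak e^2).
\]
This choice of $R$ is admissible at any active scale, so the first integral estimate follows.

Suppose that $r$ is flat and $y>0$. Then $f(y)\le d$, so $|\Xi(y)|\gtrsim A$, while $|\Xi(y+i)|\lesssim D$. Thus $A\lesssim D\log(2+\bar X/D)$ by \eqref{BG}. Since $D\lesssim\delta^{1/2}A$, this forces $\bar X\ge K^2A$. In both cases of Step 3 we get $Q\ge KA^2$. Hence $\dot G\ge-o(1)\mathfrak e^2$ at such points.

\emph{Step 5. The main case.} The cusp velocity $A/2$ cancels in \eqref{Gdot}, and so
\[
|U^-(\sigma)-U^-(\sigma_y)|\lesssim|\Xi(y)-\Xi(y+iR)|+\mathfrak e\sqrt R.
\]
The bound $\Psi\le\min(d,W/K)$ and the two lower bounds for $Q$ give $\mathrm{Err}\lesssim o(1)(Q+\mathfrak e^2+D^2)+\rho^2R+D\rho R$. Hence
\[
(\dot G)_-\lesssim L\rho\,\cE+\rho\,\mathfrak e\sqrt R+D\rho R+\rho^2R+o(1)(\mathfrak e^2+D^2).
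\]
Apply Lemma~\ref{lem:cover} to the projection of the measure $|\Xi'|^2\mathbf 1_{\mathcal A}$. It gives $\int_{\{\cE\ge k\rho R\}}\rho^2R\lesssim D^2/k^2$. Summing over dyadic multiples of $k$, we get $\int\rho\,\cE\lesssim k\int\rho^2R+D^2/k$. With $k=L\kappa^{-1/8}$, and all integrals taken over the points in the main case,
\[
\int(\dot G)_-\lesssim o(1)D^2+L^2\kappa^{-1/8}\int\rho^2R.
\]

It remains to prove that $\int\rho^2R\lesssim\xi^2+\kappa^2Ab$. Using $(y,m_1)$ as a competitor at $\sigma_y$, we see that $G(\sigma)-G(\sigma_y)\ge\frac34\rho|\sigma-\sigma_y|$. Since $|\beta|\lesssim\kappa^2A$, the $O(\rho)$-Lipschitz function $\tilde G_0$ varies by at least $\frac12\rho|\sigma-\sigma_y|$ between these points. Thus
\[
\rho^2|\sigma-\sigma_y|\lesssim\int_{e^{-2w}}^{e^{2w}}\frac{|\tilde G_0(\sigma)-\tilde G_0(\sigma')|^2}{|\sigma-\sigma'|^2}\dd\sigma'.
\]
This handles the points where $R\le2|\sigma-\sigma_y|$. At the other points $R\le2\ell_1/\kappa$. On the interval in \eqref{lower} we have $f-f_*\le g^--G+C\rho R$, and $\rho R\ll\mu'\ell_1$. So \eqref{lower} gives $\int_{|\sigma'-\sigma|\le CR}(g^--G)\gtrsim\mu'\ell_1^2\gtrsim AR^2$. By Lemma~\ref{lem:cover}, the integral of $R$ over these points is $O(b/A)$.
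\end{proof}

By \eqref{Nmono}, at an active scale $N$ has a bounded nonpositive subgradient with respect to $G$. Changing variables along the flow and using Fatou's lemma, we obtain the following rule.
\begin{equation}\label{rule}
\text{To bound $\Dt N$, differentiate as if $G_t=-U^-G_\sigma$, and add $C\textstyle\int_{r-w}^{r+w}(\dot G)_-\dd s$.}
\end{equation}

\subsection{General scales}

\begin{lemma}\label{lem:crude}
For all $r\le m$ we have $\Dt(\eta N)+J\lesssim\kappa^{1/2}S^2+\delta^{1/4}D^2$.
\end{lemma}
\begin{proof}
We have $J\lesssim\nu S^2$. If $\eta=0$, then $\Dt(\eta N)\le0$. At an active scale, \eqref{rule}, Lemma~\ref{lem:contact} and \eqref{rates} bound every term by $C\kappa^{1/2}S^2$, except the one in which $\cR$ is differentiated.

That term occurs only if, say, $|A^-|\le2\kappa A$. It is at most $C\delta^{1/4}(e^r|\partial_tA^-|+\kappa S^2)$. If $D\ge cS$, then $e^r|\partial_tA^-|\lesssim D^2$. Otherwise \eqref{local} and \eqref{onesided} give
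$e^r|\partial_tA^-|\lesssim A\|a^-\|_{L^1}+D(|A^-|+D)\lesssim\kappa A^2+D^2$.
\end{proof}

\subsection{Flat scales}
The error $\kappa^{1/2}S^2$ cannot be summed over a long run of flat scales. There we need exact cancellations. Let $\mathcal G=\{r\le m:D\le\delta S\}$.

\begin{lemma}\label{lem:flat}
Within distance $1$ of $\mathcal G$ we have $\Dt N+J\le\partial_r\Pi+o(1)D^2$ for a Lipschitz function $\Pi=O(\kappa S^2)$.
\end{lemma}
\begin{proof}
All scales within distance $\tau_0=\frac12\log(1/\delta)$ of $r$ are flat and have the same orientation. Put
\[
\gamma=\vartheta(A^-/A),\qquad B=\gamma A,\qquad\tilde U=U^--A/2,\qquad\Delta=\xi+b.
\]
We have $|\beta|\lesssim\kappa^2A$ and $|A^--\beta|\lesssim\Delta$. Together with \eqref{onesided}, this gives
\[
|B-\beta|\lesssim\Delta,\qquad|B-A^-|\lesssim D^2/A,\qquad|B'|\lesssim\Delta+\kappa D.
\]
We write $\equiv$ for equality modulo fluxes $\partial_rO(\kappa S^2)$ and errors $O(D\Delta)+o(1)D^2$.

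\emph{Step 1. Terms of first order.} Call $\mathcal L(r)=\sum_\pm\int k^\pm(s-r)a^\pm(s)\dd s$ \emph{balanced} if the fixed kernels satisfy $\int k^\pm=0$ and $|k^\pm|\lesssim e^{-|s|}$. Put $k_1^\pm=\int sk^\pm$. Let $\Gamma(0)=0$ and $|\Gamma'|\lesssim1$ on $[-\kappa,\kappa]$. We claim that
\begin{equation}\label{first}
A\Gamma(\gamma)\mathcal L\equiv A\Gamma(\gamma)(k_1^+A'+k_1^-B')\equiv\Big(k_1^-\Gamma-\tfrac12\frac{\mathrm d}{\mathrm d\gamma}\big[(k_1^++k_1^-\gamma)\Gamma\big]\Big)A^2\gamma'.
\end{equation}
Indeed, integrating the kernels gives $\mathcal L=\partial_r(k_1^+A+k_1^-B+O(D))$, while $|\partial_r(A\Gamma(\gamma))|\lesssim\kappa D+\Delta$. This proves the first relation. The two sides of the second differ by the derivative of $\frac12A^2(k_1^++k_1^-\gamma)\Gamma$.

\emph{Step 2. The first term of $N$, together with $J$.} Let $b_0=\int\phi\,\sigma^{-1}(\min(g^-,0)-G)\dd s$, where $\phi=\phi(s-r)$. Then $0\le b_0\lesssim\kappa^2A$. By \eqref{onesided},
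\begin{equation}\label{b0}
b\lesssim\int_{r-2w}^{r+2w}b_0+D^2/A.
\end{equation}
The set $\{a^+<0\}$ has measure $O(D^2/A^2)$ in the window. So the term of $J$ containing $a^+_-$ is $O(\nu D^2)$. Similarly $\cK a^+_-\lesssim D^2/A$, since $a^+_-\le(a^+-A)^2/A$. Hence $J\le-\int\phi\,\sigma^{-1}G\,\cK a^+-cAb_0+o(1)D^2$. Adding the transport term from \eqref{rule}, we are left with
\[
\int\phi\Big(2U^-G_\sigma-\frac G\sigma\cK a^+\Big)=A\,\partial_r\!\int\phi\frac G\sigma+2\int\phi\,\tilde UG_\sigma-\int\phi\frac G\sigma\,\cK(a^+-A).
\]
Let $j(r)=e^{-r}\int\psi(s-r)g^-\dd s$. Then $\|G/\sigma-B\|_{L^1}\lesssim\Delta+|j|$ on the window. So, up to $O(D|j|)$, the last expression is
\begin{equation}\label{list1}
\equiv B\Big(-A'+2\int\phi\,\tilde U-\int\phi\,\cK(a^+-A)\Big).
\end{equation}
The bracket is balanced, up to the far field term $O(D^2/S)$.

Since $\psi'$ annihilates $1$ and $e^s$, we have $|\partial_r(e^rj)|\lesssim e^r\Delta$. Also $|j|\lesssim D$. Therefore
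\begin{equation}\label{offset}
|j(r)|\lesssim\int_0^{\tau_0}e^{-\tau}\Delta(r-\tau)\dd\tau+o(1)D.
\end{equation}

\emph{Step 3. The corrector.} Expanding \eqref{logeq} about the cusp, we get $e^r\partial_tA=A\mathcal L_1+B\mathcal L_2+O(D^2)$ with $\mathcal L_1,\mathcal L_2$ balanced. Apply Proposition~\ref{prop:Q} with $\bar U=A/2$. Modulo $\equiv$, the contribution of the $\cQ$ term is at most
\begin{equation}\label{list2}
-\tfrac12\kappa^{-1/2}\xi^2+\kappa^{-1/2}\gamma^2\big(A\mathcal L_3-c_1A\mathcal L_1-c_1B\mathcal L_2\big).
\end{equation}
Here $\mathcal L_3$ is the balanced term given by $\int k_0\tilde U$. The term $\kappa e^rA$ of $N$ contributes the flux $\kappa c_\phi\partial_r\int\phi\,\partial_tg^+$.

Apply \eqref{first} with $\Gamma=\gamma$, $\kappa^{-1/2}\gamma^2$ and $\kappa^{-1/2}\gamma^3$. It shows that \eqref{list1} and the second term of \eqref{list2} add up to $\equiv\mathcal P(\gamma)A^2\gamma'$. The polynomial $\mathcal P$ is $O(1)$ on $[-\kappa,\kappa]$, and it depends only on $\kappa$ and the fixed kernels. We now define $\cR$ by
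\begin{equation}\label{defR}
\frac\pi8(1-\gamma^2)\cR'+\frac12\cR=-\mathcal P,\qquad\cR(0)=0.
\end{equation}

\emph{Step 4. The normal form.} At flat scales the remaining term of $N$ is $e^r\cR(\gamma)q$, without truncation. We have $e^r|\partial_t\gamma|\lesssim\Delta+\kappa D+D^2/A$ and $|q|\lesssim D$. So the term in which $\cR$ is differentiated is $\equiv0$. Next,
\[
e^r\partial_tq=-\int\psi\,(U^+g^+_\sigma-U^-g^-_\sigma)=A\mathcal L_4+B\mathcal L_5+O(D^2),
\]
with $\mathcal L_4,\mathcal L_5$ balanced. Their first moments are found by inserting affine $a^\pm$, for which $2U^\pm=a^\mp+\frac\pi2a_s^\pm$. Thus \eqref{first} gives
\[
\cR\,e^r\partial_tq\equiv-\frac\cR2\Big(BA'-AB'+\frac\pi2(AA'-BB')\Big)\equiv\Big(\frac\cR2+\frac\pi8(1-\gamma^2)\cR'\Big)A^2\gamma'.
\]
By \eqref{defR}, this cancels $\mathcal P(\gamma)A^2\gamma'$.

\emph{Step 5. Absorbing the errors.} With Lemma~\ref{lem:contact} we have shown that, modulo a flux,
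\[
\Dt N+J\le-\tfrac14\kappa^{-1/2}\xi^2-cAb_0+CD(\Delta+|j|)+o(1)(D^2+Ab).
\]
Use \eqref{offset}, then $D\Delta\lesssim\kappa^{1/8}D^2+\kappa^{-1/8}\xi^2+\delta^{1/2}Ab$, and then \eqref{b0}. The functions $\kappa^{-1/2}\xi^2$ and $Ab_0$ are $O(\kappa S^2)$, so replacing their translates by their values at $r$ only changes the flux. All errors other than $o(1)D^2$ are then absorbed by the two negative terms.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $\chi=(1-\operatorname{dist}(r,\mathcal G))_+$. It has compact support, and $\lambda$ is locally constant there. In \eqref{dZ} we use Lemma~\ref{lem:flat} with weight $\chi\lambda$, and Lemma~\ref{lem:crude} with weight $(1-\chi)\lambda$. After integrating the flux by parts, every multiple of $S^2$ is supported off $\mathcal G$, where $S\le D/\delta$. Hence
\[
\int_{-\infty}^m\lambda\big(\Dt(\eta N)+J\big)\le\big(o(1)+C\kappa^{1/2}\delta^{-2}\big)\int_{-\infty}^m\lambda D^2\le o(1)(P+\Omega^2).
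\]
Lemma~\ref{lem:linear} and \eqref{SD} now give $\Dt Z\le-cX^2/\ell+C\Omega^2$. By \eqref{top}, $\Omega^2\lesssim(\mu^2+\Theta^2)\ell+K^{-2}X^2/\ell$, and the last term is absorbed.
\end{proof}

\section{H\"older regularity via a Harnack inequality}\label{sec:holder}

From now on $\kappa$ is fixed. Let $\langle x\rangle=(1+x^2)^{1/2}$ and $L=\log(1/\alpha)$. Constants do not depend on $\alpha$. We use the standard bound $[u]_{C^\alpha}\lesssim\alpha^{-1}[\theta]_{C^\alpha}$ for $\alpha\le1/2$.

\subsection{A weak Harnack inequality}

\begin{lemma}\label{lem:harnack}
There is $p>0$ such that the following holds for all small $\alpha$. Let $\theta$ be a smooth solution on $[0,1]$ which vanishes on a trajectory $x_0(t)$. Suppose that for all $t$,
\[
[\theta(t)]_{C^\alpha}\le3,\qquad\theta\ge1-\big(\alpha^{-4}\langle x-x_0(t)\rangle\big)^\alpha.
\]
Then at time $1$, for $0<\ell\le1$,
\[
\fint_{|x-x_0|\le\ell}|\theta|\lesssim\ell^p+\alpha L,\qquad\int_{|x-x_0|\le1}\frac{|\theta|}{|x-x_0|}\dd x\lesssim L^2.
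\]
\end{lemma}
\begin{proof}
The barrier $\mathcal B=5\alpha L+8\alpha\langle x-x_0(t)\rangle^{1/4}$ satisfies $\theta+\mathcal B\ge0$, $|\mathcal B_x|\lesssim\alpha$ and $|\mathcal B_t+u\mathcal B_x|\lesssim1$. Let $p\le1/4$ be small, let $C_1$ be large, and assume $\alpha\le p$. With $\ell=e^{2m}$, put
\[
\varpi=C_1(\ell/t)^p,\qquad\mu=p\varpi/\ell,\qquad\Phi(t,x,m)=Z_m^\mu-\varpi-K(\theta+2\mathcal B).
\]
We claim that $\Phi<0$. By Lemma~\ref{lem:param}(a), $Z_m^\mu\le C_\theta\log(1+\ell)$. So $\Phi<0$ if $t$ is small, or if $|x|$ or $|m|$ is large. If the claim fails, let $(t,x,m)$ be a zero of $\Phi$ with $t$ minimal. There $Z\ge\varpi$, and $(x,m)$ maximizes $\Phi(t,\cdot,\cdot)$.

Compare $m$ with $m-1$. Lemma~\ref{lem:param}(a),(b) give $p\varpi\lesssim\ell^\alpha+\kappa p\varpi$. For large $C_1$ this forces $\ell\le t$. In particular $\mu\ge pC_1$, so $\nu\mu\ge C\alpha$. Maximality in $x$ gives (H1). The inequality $\theta+\mathcal B\ge0$ gives
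\[
f(z)\ge-Z/K-C\alpha\min(|z|,|z|^{1/4}),
\]
which implies (H2). Maximality in $m$ gives (H3). Together with Lemma~\ref{lem:param}(c), it also gives
\[
\int_{\ell<|z|<\varrho}|f|\frac{\mathrm dz}{|z|}\lesssim(p\varpi+Z/K)(\varrho/\ell)^{1/4},\qquad\varrho\ge\ell.
\]
Hence $(\mu+\Theta)\ell\lesssim(p+K^{-1})Z$, with a constant independent of $p$ and $\kappa$. Since $Z\lesssim X$, for small $p$ Proposition~\ref{prop:key} yields $\Dt Z\le-c\varpi^2/\ell$. We handle the time dependence of $\mu$ by Lemma~\ref{lem:param}(a), and obtain
\[
0\le\Dt\Phi\le-c\varpi^2/\ell+C\varpi/t+CK.
\]
Since $\ell\le t\le1$, we have $\varpi/\ell\ge C_1/t$ and $\varpi^2/\ell\ge C_1^2$. This is a contradiction for large $C_1$, which proves the claim.

Since $N\ge0$, at time $1$ we have for all $x$ and $\ell$
\begin{equation}\label{harn}
\int_{|z|\le\ell}|f|\frac{\mathrm dz}{|z|}\lesssim\ell^p+(\theta+2\mathcal B)(x)+\int_{|z|\le\ell_*}f_-\frac{\mathrm dz}{|z|}.
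\end{equation}
For the first estimate, let $x$ minimize $\theta+2\mathcal B+\alpha L|x-x_0|/\ell$. Then $|x-x_0|\lesssim\ell$, $|\theta(x)|+\mathcal B(x)\lesssim\alpha L$, and $f_-\lesssim\alpha L|z|/\ell$. Apply \eqref{harn} at scale $C\ell$. For the second estimate take $x=x_0$ and $\ell=1$. Then $f_-\lesssim\min(\alpha L,|z|^\alpha)$ for $|z|\le\ell_*$, so the last integral in \eqref{harn} is $O(L^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By scaling we may assume that $\|\theta_0\|_{L^\infty}=1$. By time reversal it suffices to show that the finite number $\mathcal N=\sup_{0<t\le T}t^\alpha[\theta(t)]_{C^\alpha}$ is at most $8$. Suppose that it is not. Choose $t$ and two points at distance $\ell$ whose values differ by $k\le2$, with $t^\alpha k\ge2^{-\alpha}\mathcal N\ell^\alpha$.

Rescale and add a constant, so that these points are at distance $1$ and carry the values $0$ and $1$. The time $t$ becomes $tk/\ell\ge2(\mathcal N/4)^{1/\alpha}\ge4/\alpha$. Translate this time to $0$. On $[-2/\alpha,0]$ we then have $[\theta]_{C^\alpha}\le4^\alpha$.

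Let $x_0(t)$ and $x_1(t)$ be the trajectories carrying the values $0$ and $1$. Their distance $\varrho(t)$ satisfies $\varrho(0)=1$ and $|\varrho'|\lesssim\varrho^\alpha/\alpha$. Hence $\varrho\le\alpha^{-3}$ on $[-2/\alpha,0]$. Moreover
\[
\theta\ge1-(4|x-x_1|)^\alpha,\qquad1-\theta\ge1-(4|x-x_0|)^\alpha.
\]
Consider a subinterval of length at most $1/\alpha$, and dilate space and time by its length. Then Lemma~\ref{lem:harnack} applies to $\theta$ along $x_0$. It also applies to the time reversal of $1-\theta$ along $x_1$.

We first improve the bound on $\varrho$. Let $-1\le t<0$. Use the second estimate of the lemma for $\theta$ on $[t-1,t]$, and for $1-\theta$ on $[t,0]$. On the remaining scales up to $2\alpha^{-3}$ we use $|\theta|\lesssim1$. The formula for $u(x_1)-u(x_0)$ gives
\[
|\varrho'(t)|\lesssim1+\int_{|z|\le2\alpha^{-3}}\frac{|\theta(x_0+z)|+|\theta(x_1+z)-1|}{|z|}\dd z\lesssim L^2+\log\frac1{|t|}.
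\]
Thus $\varrho(-1)\lesssim L^2$.

Now use the first estimate of the lemma twice at time $-1$. For $1-\theta$ on $[-1,0]$, it shows that $\theta$ has mean at least $1/2$ on an interval of universal length around $x_1(-1)$. For $\theta$ on $[-1-1/\alpha,-1]$, it bounds the mean of $|\theta|$ around $x_0(-1)$. Together,
\[
L^{-2}\lesssim\fint_{|x-x_0(-1)|\le CL^2}|\theta(-1,x)|\dd x\lesssim(\alpha L^2)^p+\alpha L.
\]
This is false if $\alpha$ is a sufficiently small universal constant. \qed

\section{Remaining questions}\label{sec:open}

The best exponent in Theorem~\ref{thm:main} is unknown. The computations of \cite{Wang} suggest that it is at most about $0.32$.

Silvestre and Vicol also conjectured a bound that is uniform in a vanishing viscosity. Our proof does not give this, for two reasons. The functional $Z$ is not convex in $\theta$, so diffusion need not have a favorable sign in Proposition~\ref{prop:key}. Also, the last step uses time reversal. Theorem~\ref{thm:main} does show that the shrinking semicircle is not a pointwise limit of uniformly bounded smooth solutions of \eqref{CCF} on $(-1,0)$.

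\end{document}
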